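\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Homeo}{Homeo}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cs}{\mathrm C^*}

\title[$\mathrm C^*$-algebras of topological full groups]{Strong orbit equivalence and $\mathrm C^*$-algebras of topological full groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

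\begin{document}

\begin{abstract}
Given a minimal homeomorphism $T$ of the Cantor set, we study how much of $T$ is remembered by the group $\Cs$-algebra of $[[T]]'$, the commutator subgroup of its topological full group. We show that strongly orbit equivalent systems give isomorphic $\Cs$-algebras, and that systems which give isomorphic $\Cs$-algebras are orbit equivalent. In the absence of infinitesimals, this is a complete classification. The main tool is a cohomology vanishing theorem, in operator norm, for amenable groups of permutations of $\Z$.

As an application, we obtain continuum many pairwise non-isomorphic, finitely generated, simple groups with the same $\Cs$-algebra.
\end{abstract}
\maketitle

\section{Introduction}

A minimal homeomorphism $T$ of the Cantor set $X$ has two much studied algebraic invariants. T.~Giordano, I.~Putnam and C.~Skau proved that the crossed product $C(X)\rtimes_T\Z$ classifies $T$ up to strong orbit equivalence (\cite{GPS95}), whereas the topological full group $[[T]]$ classifies it up to the much finer relation of flip conjugacy (\cite{GPS99}). The commutator subgroup $[[T]]'$ already determines the flip conjugacy class (\cite{BM}). It is simple, it is finitely generated when $T$ is a subshift (\cite{Ma06}), and it is amenable (\cite{JM}).

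The problem we address is the isomorphism problem for the group $\Cs$-algebras $\Cs([[T]]')$: do they remember the group, or only the crossed product? The closest earlier work concerns one quotient. E.~Scarparo (\cite{Sc}) showed that the canonical map from $\Cs([[T]]')$ to the crossed product takes the augmentation ideal onto a hereditary $\Cs$-subalgebra, and K.~A.~Brix and Scarparo (\cite{BS}) proved the corresponding result for topological full groups of ample groupoids. To our knowledge, the problem had not been decided for any pair of systems which are strongly orbit equivalent but not flip conjugate.

The main theorem reads:

\begin{theorem*}[Theorems~\ref{main} and~\ref{converse}]
Let $T$ and $S$ be minimal homeomorphisms of the Cantor set, and consider the following conditions:
\begin{enumerate}
\item[(i)] $T$ and $S$ are strongly orbit equivalent;
\item[(ii)] $\Cs([[T]]')\cong\Cs([[S]]')$;
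\item[(iii)] $T$ and $S$ are orbit equivalent, and their crossed products are stably isomorphic.
\end{enumerate}
Then \textup{(i)$\implies$(ii)$\implies$(iii)}. Condition \textup{(i)} also implies that $\Cs([[T]])\cong\Cs([[S]])$.
\end{theorem*}

If the dimension group of $T$ has no non-zero infinitesimals, then (i) and (ii) are equivalent (Corollary~\ref{class}). We do not know whether this holds in general (see Remark~\ref{gap}).

A finite simple group is determined by its complex group algebra (see \cite{TV}). Combining the main theorem with a result of F.~Sugisaki (\cite{Su}), we find that finitely generated simple groups behave very differently:

\begin{theorem*}[Corollary~\ref{many}]
For every minimal homeomorphism $T$ of the Cantor set, there are continuum many pairwise non-isomorphic, finitely generated, simple and amenable groups whose $\Cs$-algebra is isomorphic to $\Cs([[T]]')$.
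\end{theorem*}

In particular, an infinite, finitely generated, simple group can have the same $\Cs$-algebra as a locally virtually abelian group (Example~\ref{subst}).

One step of our proof resembles the mechanism behind the theorem of Brix and Scarparo (\cite[Lemma 4.1]{BS}). Once a clopen set has three disjoint translates, linear combinations of their permutations give a full matrix algebra on the complement of the invariant vectors. In \cite{BS} this is used in a single representation. We work in all representations at once, by placing a copy of $\Sym(3)$ on each level of a tall Rokhlin tower. This gives a substitute, inside the group $\Cs$-algebra, for Berg's technique as applied by Putnam to crossed products (\cite{Pu}).

Several ideas are borrowed. We pass from an estimate off a small set to an estimate in norm in the spirit of property (SI) of H.~Matui and Y.~Sato (\cite{MS}) and its equivariant version (\cite{Sz}). The cyclic shift used for this is familiar from stable uniqueness theorems (see, e.g., \cite{DE}). Approximating one system by another comes from the work of H.~Lin and Matui on approximate conjugacy (\cite{LM}), and local homomorphisms like those of Section~\ref{iso} were used by R.~Grigorchuk and K.~Medynets (\cite{GM}).

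Here is an outline of the paper. Section~\ref{pre} recalls the results about Cantor minimal systems and their full groups on which we rely.

In Section~\ref{coc}, we show that a natural cocycle of an amenable group of permutations of $\Z$ is a norm limit of coboundaries (Theorem~\ref{vanish}).

In Section~\ref{iso}, we deduce a uniqueness statement for local homomorphisms between topological full groups, and construct the isomorphisms by an intertwining argument.

In Section~\ref{rec}, we recover the hereditary subalgebra of \cite{Sc,BS} from $\Cs([[T]]')$ and give the applications.

\section{Preliminaries}\label{pre}

Throughout, $X$ is the Cantor set, $T$ and $S$ are minimal homeomorphisms of $X$, and $\N=\{0,1,2,\dots\}$. The commutator subgroup of a group $\Gamma$ is written $\Gamma'$.

\subsection{Cantor minimal systems}
The group $\Homeo(X)$ is a metrizable topological group. The basic neighborhoods of $T$ are the sets $\{R\mid RA=TA\text{ for all }A\in\mathcal P\}$, where $\mathcal P$ is a clopen partition of $X$.

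Let $M(T)$ be the set of $T$-invariant probability measures. The \emph{dimension group} of $T$ is
\[
K^0(T):=C(X,\Z)/\{f-f\circ T\mid f\in C(X,\Z)\},
\]
ordered by the classes of non-negative functions, with order unit $[1_X]$. The subgroup $\Inf(T)$ of \emph{infinitesimals} consists of the classes with integral zero for all $\mu\in M(T)$; it depends only on the order structure. The crossed product $A_T:=C(X)\rtimes_T\Z$ is simple, and its ordered $K_0$-group is $K^0(T)$. Its tracial states are obtained by composing the measures in $M(T)$ with the canonical conditional expectation.

The systems $T$ and $S$ are \emph{orbit equivalent} if some homeomorphism takes $T$-orbits onto $S$-orbits. They are \emph{strongly orbit equivalent} if this can be done so that each of the two orbit cocycles has at most one point of discontinuity.

\begin{theorem}[{\cite[Theorems 2.1 and 2.2]{GPS95}}]\label{gps}
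The systems $T$ and $S$ are strongly orbit equivalent if and only if $K^0(T)\cong K^0(S)$ as ordered groups with unit, if and only if $A_T\cong A_S$. They are orbit equivalent if and only if $K^0(T)/\Inf(T)\cong K^0(S)/\Inf(S)$ as ordered groups with unit.
\end{theorem}

Every isomorphism $K^0(T)\to K^0(S)$ of ordered groups with unit is induced by a homeomorphism of $X$ (\cite{Kr}; see also \cite[Section 2]{LM}).

\subsection{Topological full groups}
The \emph{topological full group} $[[T]]$ consists of the homeomorphisms of the form $g(x)=T^{n_g(x)}x$, with $n_g\colon X\to\Z$ continuous. It is countable, and it is amenable by the theorem of K.~Juschenko and N.~Monod (\cite{JM}). The \emph{support} $\{x\mid gx\neq x\}$ of each $g\in[[T]]$ is clopen. Given a clopen set $U$, let $[[T]]_U$ be the subgroup of elements supported in $U$.

For clopen sets $A$ and $B$, the following hold (\cite[Section 3]{GPS99} and \cite[Lemma 2.5]{GW}):
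\begin{enumerate}
\item[(C1)] If $[1_A]=[1_B]$ in $K^0(T)$, then $gA=B$ for some $g\in[[T]]$.
\item[(C2)] If $\mu(A)<\mu(B)$ for all $\mu\in M(T)$, then $gA\subset B$ for some $g\in[[T]]$.
\end{enumerate}

If $g\in[[T]]$ and $A\cap gA=\emptyset$, the \emph{swap} of $A$ and $gA$ is the involution which is $g$ on $A$, $g^{-1}$ on $gA$ and the identity elsewhere. For $x\in X$, let $L_x\leq[[T]]$ be the stabilizer of the set $\{T^nx\mid n\in\N\}$. We need the following results from \cite[Section 5]{GPS99}, \cite[Sections 3--5]{Ma06} and \cite{BM}.
\begin{enumerate}
\item[(F1)] $L_x$ is an increasing union of finite products of finite symmetric groups, whose transpositions are swaps.
\item[(F2)] The \emph{index} $g\mapsto\int n_g\,d\mu$ does not depend on $\mu\in M(T)$ and is a homomorphism onto $\Z$. Its kernel $[[T]]_0$ equals $L_xL_y$ whenever $x$ and $y$ lie in different orbits.
\item[(F3)] There is a surjective homomorphism $\sgn\colon[[T]]_0\to K^0(T)/2K^0(T)$ which sends the swap of $A$ and $gA$ to the class of $1_A$. Its kernel is $[[T]]'$, and $L_x\cap[[T]]'=L_x'$.
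\item[(F4)] $[[T]]'$ is simple, and it is finitely generated if and only if $T$ is conjugate to a subshift. If $[[T]]'\cong[[S]]'$, then $T$ is conjugate to $S$ or to $S^{-1}$.
\end{enumerate}

If $w\in[[T]]$ has order $3$, its support can be written as $A\sqcup wA\sqcup w^2A$ with $A$ clopen. Permuting these three sets by powers of $w$ gives an embedding of $\Sym(3)$ into $[[T]]$, with the same support, which sends $r:=(1\,2\,3)$ to $w$. In particular, $w$ is a commutator.

\begin{lemma}\label{local}
Let $U\subset X$ be non-empty and clopen.
\begin{enumerate}
\item[(i)] We have $[[T]]=[[T]]'\,[[T]]_U$ and $[[T]]'\cap[[T]]_U=([[T]]_U)'$. The latter group is simple.
\item[(ii)] Every element of $[[T]]'\cap[[T]]_U$ is a product of at most twelve elements of order $3$ in $[[T]]_U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The group $[[T]]_U$ is the topological full group of the first return map $T_U$, and the inclusion $C(U,\Z)\subset C(X,\Z)$ induces an isomorphism $K^0(T_U)\cong K^0(T)$. By (F1) and (F2), $[[T_U]]_0$ is generated by swaps. By Kac's formula, $T_U$ has index $1$ in $[[T]]$. Hence the index and the map $\sgn$ of $T$ restrict to those of $T_U$, and the claims follow from (F2)--(F4).

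(ii) By (i), we may assume that $U=X$. Fix $x$ and $y$ in different orbits. If $A\cap TA=\emptyset$ and $x,y\notin TA$, then the swap of $A$ and $TA$ lies in $L_x\cap L_y$. Every clopen set is a finite disjoint union of translates of such sets $A$, so $\sgn$ is surjective on $L_x\cap L_y$. Given $w\in[[T]]'$, write $w=ab$ with $a\in L_x$ and $b\in L_y$, and take $t\in L_x\cap L_y$ with $\sgn t=\sgn a$. Then $w=(at^{-1})(tb)\in L_x'L_y'$.

By (F1), it remains to write an even permutation as a product of six permutations of order dividing $3$. Since $(1\,2)(3\,4)=(1\,2\,3)(2\,3\,4)$, two factors suffice for an even involution, and also for any product of two transpositions. An even permutation is a product $t_1t_2$, where $t_1^2=t_2^2=1$ and $t_1,t_2$ have the same parity. If both are even, we are done. Otherwise, let $\tau_i$ be a transposition occurring in $t_i$, and write $t_1t_2=(t_1\tau_1)(\tau_1\tau_2)(\tau_2t_2)$.
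\end{proof}

\subsection{Group $\Cs$-algebras}
Let $u\in A_T$ be the unitary implementing $T$. The canonical representation of $[[T]]$ is given by $\pi_T(g):=\sum_j u^j1_{\{n_g=j\}}$. Put
\[
H_T:=\overline{\Span}\{1-\pi_T(g)\mid g\in[[T]]\}.
\]

\begin{theorem}[{\cite[Theorems 3.5 and 3.7]{Sc}, \cite[Theorem 4.3]{BS}}]\label{her}
The representation $\pi_T$ weakly contains the trivial representation, and $H_T$ is a hereditary $\Cs$-subalgebra of $A_T$. The images of $[[T]]$ and $[[T]]'$ under $\pi_T$ generate the same $\Cs$-algebra.
\end{theorem}

Let $I_T\subset\Cs([[T]]')$ be the augmentation ideal, and let $J_T$ be the kernel of $\pi_T$ on $\Cs([[T]]')$. By Theorem~\ref{her}, $J_T\subset I_T$ and $I_T/J_T\cong H_T$.

We regard $\Cs([[T]]')$ as a subalgebra of $\Cs([[T]])$, and set
\[
\mathcal U_T:=\{vg\mid v\in\Cs([[T]]')\text{ unitary},\ g\in[[T]]\}.
\]
This is a group of unitaries which normalizes $\Cs([[T]]')$. It is closed, because elements coming from different cosets of $[[T]]'$ are orthogonal for the canonical trace, and so are at distance at least $\sqrt2$.

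\section{Cocycles of groups permuting the integers}\label{coc}

In this section, we prove the cohomology vanishing theorem on which the isomorphisms rest. No dynamics is involved yet.

Let
\[
\Delta:=\Big(\bigoplus_{\Z}\Sym(3)\Big)\rtimes\Sym_{\mathrm{fin}}(\Z),
\]
where the group of finitely supported permutations acts by permuting the summands. It is the union of the finite groups $\Delta_m:=\Sym(3)^{[-m,m]}\rtimes\Sym([-m,m])$. Let $r_j\in\Delta'$ be the copy of $r$ at the site $j\in\Z$.

Every permutation $g$ of $\Z$ induces an automorphism $\alpha_g$ of $\Delta$, and hence of $\Cs(\Delta')$, by relabeling the sites. If $|g|:=\sup_j|g(j)-j|$ is finite, define
\[
c_g:=\prod_{j\in\N\setminus g\N}r_j\prod_{j\in g\N\setminus\N}r_j^{-1}\in\Delta'.
\]

The $r_j$ generate a copy of $C(\Sigma)$ in $\Cs(\Delta')$, where $\Sigma:=\{-1,0,1\}^{\Z}$ and $r_j$ is the function $\sigma\mapsto\exp(2\pi i\sigma_j/3)$. Permutations act on $\Sigma$ by $(g\sigma)_{g(j)}=\sigma_j$, and $\alpha_g(1_E)=1_{gE}$ for every clopen $E\subset\Sigma$. For a finitely supported $a\colon\Z\to\mathbb R$, let $\langle a\rangle\in C(\Sigma)$ be the function
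\[
\langle a\rangle(\sigma):=\frac{2\pi}3\sum_ja(j)\sigma_j.
\]
Then $\alpha_g\langle a\rangle=\langle a\circ g^{-1}\rangle$ and $c_g=\exp(i\langle1_\N-1_\N\circ g^{-1}\rangle)$.

We now replace $1_\N$ by a slowly varying function. For $N\geq1$, let
\[
f_N(j):=\min\{1,\max\{0,j/N\}\},\qquad b^N_g:=\langle f_N-f_N\circ g^{-1}\rangle,
\]
and $z_N:=\exp(i\langle1_\N-f_N\rangle)$. Then
\begin{equation}\label{cohom}
b^N_{gh}=b^N_g+\alpha_g(b^N_h)\quad\text{and}\quad c_g=z_N\exp(ib^N_g)\,\alpha_g(z_N)^*.
\end{equation}
The function $f_N-f_N\circ g^{-1}$ is bounded by $|g|/N$ and supported in $[-|g|,N+|g|]$. Consequently,
\begin{equation}\label{bound}
\|b^N_g\|\leq5|g|\quad\text{if }N>2|g|.
\end{equation}

The functions $b^N_g$ are not small in norm. The next two lemmas show that the set where they are not small is negligible for the comparison of projections in $\Cs(\Delta')$. The first one is reminiscent of \cite[Lemma 4.1]{BS}.

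Given a finite set $W\subset\Z$ and $0\leq n\leq|W|$, let $\nu_n$ be the uniform probability measure on the elements of $\{-1,0,1\}^W$ with exactly $n$ non-zero entries. We evaluate it on subsets of $\Sigma$ which depend only on the coordinates in $W$.

\begin{lemma}\label{compare}
Suppose that $E,E'\subset\Sigma$ depend only on the coordinates in $W$, and that $\nu_n(E)\leq\nu_n(E')$ for every $n$. Then there is $v\in\Cs(\Delta')$ with $v^*v=1_E$ and $vv^*\leq1_{E'}$.
\end{lemma}

\begin{proof}
There is an injection $Z\mapsto Z'$ from the cylinders over $W$ contained in $E$ to those contained in $E'$, which preserves the number of non-zero entries. Conjugation by a transposition in the $j$-th copy of $\Sym(3)$ changes the sign of $\sigma_j$, and $\Sym(W)$ permutes the coordinates. So there is $\gamma_Z\in\Delta$ with $\gamma_Z1_Z\gamma_Z^{-1}=1_{Z'}$. The elements of $\Delta$ which involve only sites outside $W$ commute with $1_Z$ and surject onto $\Delta/\Delta'$. Hence we can take $\gamma_Z\in\Delta'$. Put $v:=\sum_Z\gamma_Z1_Z$.
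\end{proof}

\begin{lemma}\label{rare}
Let $F$ and $K$ be finite sets of permutations $g$ of $\Z$ with $|g|<\infty$, and let $\delta>0$. Let $C\subset\Sigma$ be a cylinder obtained by prescribing non-zero values at finitely many sites. Put
\[
E_N:=\{\sigma\in\Sigma\mid|b^N_g(\sigma)|>\delta\text{ for some }g\in F\}.
\]
For all large $N$, there is $v\in\Cs(\Delta')$ with $v^*v=1_{KE_N}$ and $vv^*\leq1_{C\setminus KE_N}$.
\end{lemma}

\begin{proof}
Let $\ell$ be the number of prescribed sites. Take $d\geq1$ such that they lie in $[-d,d]$ and $|g|\leq d$ for $g\in F\cup K$. Let $N>4d$ and $W:=[-2d,N+2d]$, so that $|W|\leq2N$.

The set $KE_N$ is the union of the sets $\{|\alpha_h(b^N_g)|>\delta\}$, for $h\in K$ and $g\in F$. Each $\alpha_h(b_g^N)$ has the form $\sigma\mapsto\sum_{j\in W}a_j\sigma_j$ with $|a_j|\leq3d/N$. In particular, $\nu_n(KE_N)=0$ if $n\leq\delta N/(3d)$.

The measure $\nu_n$ is invariant under sign changes, so the coordinates $\sigma_j$ are orthogonal in $L^2(\nu_n)$. By Chebyshev's inequality,
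\[
\nu_n(KE_N)\leq\frac{18d^2|F||K|}{\delta^2N}
\]
for every $n$. On the other hand, if $n>\delta N/(3d)$ and $N\geq6d\ell/\delta$, then
\[
\nu_n(C)=\prod_{l=0}^{\ell-1}\frac{n-l}{2(|W|-l)}\geq\Big(\frac{\delta}{24d}\Big)^{\ell}.
\]
Thus, for large $N$, we have $\nu_n(KE_N)\leq\nu_n(C\setminus KE_N)$ for every $n$, and Lemma~\ref{compare} applies.
\end{proof}

The next theorem is related to the stability of the shift on a UHF algebra (\cite{BKRS}), which concerns the translations of $\Z$.

\begin{theorem}\label{vanish}
Let $\Gamma$ be an amenable group of permutations of $\Z$. Assume that every $g\in\Gamma\setminus\{1\}$ satisfies $|g|<\infty$ and moves infinitely many integers. Given a finite set $F\subset\Gamma$ and $\epsilon>0$, there are $m\in\N$ and a unitary $z\in\Cs(\Delta_m')$ such that
\[
\|c_s-z\,\alpha_s(z)^*\|<\epsilon\quad\text{for all }s\in F.
\]
\end{theorem}

\begin{proof}
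Since $\Delta'=\bigcup_m\Delta'_m$, it suffices to find $z$ in $\Cs(\Delta')$. Assume that $1\in F=F^{-1}$, and take $d\geq1$ with $|s|\leq d$ for $s\in F$. Fix an integer $k\geq1$ such that
\begin{equation}\label{k}
\frac{2(5d+4)}k+\frac9{\sqrt k}<\epsilon.
\end{equation}
Choose a non-empty finite set $\Lambda\subset\Gamma$ with $|s\Lambda\triangle\Lambda|\leq|\Lambda|/k^2$ for $s\in F$.

We first choose cylinders. For each $h\in(F\Lambda)^{-1}F\Lambda\setminus\{1\}$, pick $j_h\in\Z$ moved by $h$, in such a way that the pairs $\{j_h,h(j_h)\}$ are disjoint. Prescribe the value $1$ at each $j_h$ and the value $-1$ at each $h(j_h)$. The resulting cylinder is disjoint from its translate by each such $h$. By prescribing non-zero values at $k$ further sites, we find disjoint cylinders $C_1,\dots,C_k$ inside it. The sets $gC_p$, for $g\in F\Lambda$ and $1\leq p\leq k$, are then pairwise disjoint.

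Apply Lemma~\ref{rare} to each $C_p$, with $K:=(F\Lambda)^{-1}F^k$ and $\delta:=1/k$. We obtain a common $N>2d$ and partial isometries $v_1,\dots,v_k$. Write $b_g:=b^N_g$, $E:=E_N$ and $P:=F^kE$. For $g\in F\Lambda$ we have $P\subset gKE$, so
\begin{equation}\label{ranges}
\alpha_g(v_p^*v_p)\geq1_P\quad\text{and}\quad\alpha_g(v_pv_p^*)\leq1_{gC_p\setminus P}.
\end{equation}

Next we average over $\Lambda$. Let $u_g$ be the unitary implementing $\alpha_g$ in $\Cs(\Delta'\rtimes\Gamma)$. By \eqref{cohom}, the formula
\[
\eta_p(g):=\exp(ipb_g/k)\,u_g\qquad(0\leq p\leq k)
\]
defines unitary representations of $\Gamma$. Put $V_0:=1$ and
\[
V_p:=|\Lambda|^{-1/2}\sum_{g\in\Lambda}\eta_0(g)\,v_p\,\eta_p(g)^*\qquad(1\leq p\leq k).
\]
The element $\eta_0(g)v_p\eta_p(g)^*=\alpha_g(v_p)\exp(-ipb_g/k)$ lies in $\Cs(\Delta')$. It is a partial isometry with the same source and range projections as $\alpha_g(v_p)$. By \eqref{ranges}, these range projections are mutually orthogonal, and orthogonal to $1_P$, as $g$ runs through $F\Lambda$ and $p$ through $\{1,\dots,k\}$. It follows that $V_1,\dots,V_k$ are contractions with orthogonal ranges, and that
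\begin{equation}\label{iso-row}
(V_p1_P)^*(V_q1_P)=\delta_{p,q}1_P\qquad(0\leq p,q\leq k).
\end{equation}

Let $s\in F$ and $p\geq1$. The difference $\eta_0(s)V_p\eta_p(s)^*-V_p$ is $|\Lambda|^{-1/2}$ times a sum of $|s\Lambda\triangle\Lambda|$ partial isometries with orthogonal ranges. Hence
\[
\|\eta_0(s)V_p-V_p\eta_p(s)\|\leq1/k.
\]
Moreover, $1_E\,\eta_0(s)V_p=0$ by \eqref{ranges}, and $|b_s|\leq1/k$ off $E$. Hence
\[
\|\eta_k(s)V_p-V_p\eta_p(s)\|\leq2/k.
\]
Consider the row $V:=(V_0,\dots,V_k)$, which satisfies $\|V\|^2\leq2$, and the matrices
\begin{align*}
\Theta_s&:=\diag(\eta_0(s),\eta_1(s),\dots,\eta_k(s)),\\
\Theta'_s&:=\diag(\eta_k(s),\eta_1(s),\dots,\eta_k(s)).
\end{align*}
The two estimates above give
\begin{equation}\label{rows}
\|\eta_0(s)V-V\Theta_s\|\leq1/\sqrt k\quad\text{and}\quad\|\eta_k(s)V-V\Theta'_s\|\leq2/\sqrt k.
\end{equation}

We now intertwine $\Theta_s$ and $\Theta_s'$. The function $e:=\frac1k\sum_{l=0}^{k-1}1_{F^lE}$ equals $1$ on $E$, vanishes off $P$, and satisfies $\|\alpha_s(e)-e\|\leq1/k$ for $s\in F$. Let $\Omega\colon[0,1]\to U(k+1)$ be a $\pi$-Lipschitz path from the identity to the cyclic shift, which takes the $p$-th basis vector to the $(p+1)$-st, modulo $k+1$. We claim that the unitary $\Omega(e)\in M_{k+1}(C(\Sigma))$ satisfies
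\begin{equation}\label{shift}
\|\Theta'_s\Omega(e)-\Omega(e)\Theta_s\|\leq(5d+4)/k.
\end{equation}
Write $\Theta_s=Du_s$ and $\Theta'_s=D'u_s$, with $D,D'\in M_{k+1}(C(\Sigma))$ diagonal. The left side of \eqref{shift} equals $\|D'\Omega(\alpha_s(e))-\Omega(e)D\|$, which is at most $\pi/k+\|D'\Omega(e)-\Omega(e)D\|$. We estimate the last term pointwise. At a point of $E$, the matrix $\Omega(e)$ is the cyclic shift, $D'_0=D_k$, and $|D'_{p+1}-D_p|\leq5d/k$ for $p<k$ by \eqref{bound}. At a point outside $E$, both $D$ and $D'$ are within $1/k$ of the identity. This proves \eqref{shift}.

Finally, put
\[
y:=1+V(\Omega(e)-1)V^*\in\Cs(\Delta').
\]
Since $\Omega(e)-1$ is supported in $P$, \eqref{iso-row} shows that $y$ is a unitary. As $V_0=1$, we have $V(\Theta'_s-\Theta_s)V^*=\eta_k(s)-\eta_0(s)$. Therefore
\begin{align*}
\eta_k(s)y-y\eta_0(s)&=V(\Theta'_s\Omega(e)-\Omega(e)\Theta_s)V^*\\
&\quad+(\eta_k(s)V-V\Theta'_s)(\Omega(e)-1)V^*\\
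&\quad-V(\Omega(e)-1)(V^*\eta_0(s)-\Theta_sV^*).
\end{align*}
By \eqref{rows}, \eqref{shift} and \eqref{k}, this has norm less than $\epsilon$. Equivalently, $\|\exp(ib_s)-y\,\alpha_s(y)^*\|<\epsilon$. By \eqref{cohom}, $z:=z_Ny$ is the required unitary.
\end{proof}

The following example explains why all permutations of three sets are needed, although $c_g$ involves only cyclic ones.

\begin{example}
Replace $\Sym(3)$ by $\langle r\rangle$ in the definition of $\Delta$, and let $s(j):=j+1$. The character which sends every $r_j$ to $e^{2\pi i/3}$ and every permutation of the sites to $1$ is $\alpha_s$-invariant. It takes the value $1$ on every $z\alpha_s(z)^*$, but not on $c_s=r_0$. So $c_s$ is not a limit of coboundaries in the $\Cs$-algebra of this smaller group.
\end{example}

\section{Isomorphisms of group $\Cs$-algebras}\label{iso}

This section contains the proof of the main theorem. We begin by constructing local homomorphisms between topological full groups.

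Given $g\in[[T]]$ and $R\in\Homeo(X)$, define a continuous map $\varphi_R(g)\colon X\to X$ by
\[
\varphi_R(g)(x):=R^{n_g(x)}x.
\]
Note that $\varphi_T(g)=g$ and $\varphi_R(T^j)=R^j$. If $R\in[[S]]$ and $\varphi_R(g)$ is bijective, then $\varphi_R(g)\in[[S]]$.

\begin{lemma}\label{mult}
Let $g,h\in[[T]]$. For all $R$ close enough to $T$, the map $\varphi_R(g)$ is a homeomorphism and $\varphi_R(gh)=\varphi_R(g)\varphi_R(h)$. Moreover, $\varphi_R(g)\to g$ as $R\to T$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be a clopen partition. If $R$ is close to $T$, then $R^jx$ and $T^jx$ lie in the same atom of $\mathcal P$ for all $x\in X$ and $|j|\leq\|n_h\|_\infty$. Hence so do $\varphi_R(h)(x)$ and $h(x)$. If $n_g$ is constant on the atoms of $\mathcal P$, we obtain
\[
\varphi_R(g)\varphi_R(h)(x)=R^{n_g(hx)+n_h(x)}x=\varphi_R(gh)(x).
\]
Applying this to $(g,g^{-1})$ and $(g^{-1},g)$ gives bijectivity. The first observation also gives the convergence.
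\end{proof}

In particular, if $g\in[[T]]'$ and $R\in[[S]]$ is close enough to $T$, then $\varphi_R(g)\in[[S]]'$.

\begin{lemma}\label{exist}
Suppose that $T$ and $S$ are strongly orbit equivalent. After replacing $S$ by a conjugate, $T$ lies in the closure of the coset $S[[S]]'$, and $S$ lies in the closure of $T[[T]]'$.
\end{lemma}

\begin{proof}
By Theorem~\ref{gps} and the fact stated after it, we may assume that the identity map of $C(X,\Z)$ induces an isomorphism $K^0(T)\to K^0(S)$. Let $\mathcal P$ be a clopen partition. Then $[1_A]=[1_{TA}]$ in $K^0(S)$ for every $A\in\mathcal P$. Piecing together the maps given by (C1), we obtain $R\in[[S]]$ with $RA=TA$ for every $A\in\mathcal P$. By Lemma~\ref{local}(i), there is $h\in[[S]]$, supported in one atom of $\mathcal P$, such that $Rh\in S[[S]]'$. We still have $RhA=TA$ for $A\in\mathcal P$. The second claim follows by symmetry.
\end{proof}

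The next result says that, inside $\Cs([[S]])$, the local homomorphism $\varphi_R$ hardly depends on $R$.

\begin{proposition}\label{unique}
Let $F\subset[[T]]$ be finite and $\epsilon>0$. There is an open neighborhood $\mathcal N$ of $T$ with the following property. For every minimal homeomorphism $S$ of $X$ and all $R,R'\in\mathcal N\cap S[[S]]'$, the sets $\varphi_R(F)$ and $\varphi_{R'}(F)$ lie in $[[S]]$, and there is $v\in\mathcal U_S$ such that
\[
\|v\,\varphi_R(g)\,v^*-\varphi_{R'}(g)\|<\epsilon\quad\text{for all }g\in F.
\]
\end{proposition}

\begin{proof}
Fix $x_0\in X$, and let $[[T]]$ act on $\Z$ by $\bar g(j):=j+n_g(T^jx_0)$. By minimality, every $g\neq1$ moves infinitely many integers. Let $d\geq1$ be a bound for $\|n_g\|_\infty$, $g\in F$. Theorem~\ref{vanish} gives $m\geq d$ and a unitary $z\in\Cs(\Delta'_m)$ with
\begin{equation}\label{z}
\|c_{\bar g}-z\,\alpha_{\bar g}(z)^*\|<\epsilon/12\qquad(g\in F).
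\end{equation}
Put $M:=m+d$. Choose a clopen neighborhood $U$ of $x_0$ such that the sets $U_j:=T^jU$, $|j|\leq M$, are disjoint, and each $n_g$, $g\in F$, is constant on each of them. Call a homeomorphism $Q$ \emph{admissible} if $Q^jU=U_j$ for $|j|\leq M$ and $\varphi_Q(g)$ is bijective for $g\in F$.

Partition $U$ into clopen sets $B_i$ with constant first return time $t_i$, so finely that each $n_g$, $g\in F$, is constant on each of the sets $T^jB_i$, $0\leq j<t_i$. We call these sets levels; they partition $X$. By Lemma~\ref{mult}, $T$ has an open neighborhood $\mathcal N$ consisting of admissible homeomorphisms which map every level $L$ onto $TL$.

\smallskip
\emph{Claim.} Let $Q\in[[S]]$ be admissible and let $w\in[[S]]_U$ have order $3$. Then $wQ$ is admissible, and there is a unitary $y\in\Cs([[S]]')$ such that $\|y\varphi_Q(g)y^*-\varphi_{wQ}(g)\|<\epsilon/12$ for $g\in F$.
\smallskip

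To see this, take a homomorphism $\kappa\colon\Sym(3)\to[[S]]_U$ with $\kappa(r)=w$. Define a homomorphism $\iota\colon\Delta_M\to[[S]]$ as follows. On the $j$-th copy of $\Sym(3)$ it is $Q^j\kappa(\cdot)Q^{-j}$. It sends a permutation $\tau$ of $[-M,M]$ to the map which is $Q^{\tau(j)-j}$ on $U_j$ and the identity elsewhere. Let $g\in F$. For $|j|\leq m$, the homeomorphism $\varphi_Q(g)$ agrees with $Q^{\bar g(j)-j}$ on $U_j$. Hence
\begin{equation}\label{cov}
\varphi_Q(g)\,\iota(\gamma)\,\varphi_Q(g)^{-1}=\iota(\alpha_{\bar g}(\gamma))\qquad(\gamma\in\Delta_m).
\end{equation}

The maps $wQ$ and $Q$ differ only on $U_{-1}$, which both send onto $U_0$. So $\varphi_{wQ}(g)(x)=\varphi_Q(g)(x)$, unless the $Q$-orbit segment from $x$ to $Q^{n_g(x)}x$ contains a step between $U_{-1}$ and $U_0$. Such a step occurs exactly when $x\in U_j$ for some $j$ with $j<0\leq\bar g(j)$ or $\bar g(j)<0\leq j$. In these two cases,
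\[
\varphi_{wQ}(g)(x)=Q^{\bar g(j)}w^{\pm1}Q^{-j}x=\iota(r_{\bar g(j)})^{\pm1}\varphi_Q(g)(x),
\]
with the plus sign in the first case and the minus sign in the second. Thus
\begin{equation}\label{twist}
\varphi_{wQ}(g)=\iota(c_{\bar g})\,\varphi_Q(g).
\end{equation}
In particular, $wQ$ is admissible. Put $y:=\iota(z)$, which lies in $\Cs([[S]]')$. By \eqref{cov}, $y\varphi_Q(g)y^*=\iota(z\alpha_{\bar g}(z)^*)\varphi_Q(g)$. The claim now follows from \eqref{z} and \eqref{twist}.

\smallskip
Let $R,R'\in\mathcal N\cap S[[S]]'$. Define $h\in[[S]]$ to be $(R')^jR^{-j}$ on the level $T^jB_i$. Then $h$ preserves every level, so $n_g\circ h=n_g$ and
\[
h\,\varphi_R(g)\,h^{-1}=\varphi_{hRh^{-1}}(g)\qquad(g\in F).
\]
Moreover, $hR=R'h$ on $T^jB_i$ whenever $j<t_i-1$. The union of the remaining levels is $(R')^{-1}U$. Hence $hRh^{-1}=wR'$, where $w$ is supported in $U$. Since $R$ and $R'$ lie in the same coset of $[[S]]'$, we also have $w\in[[S]]'$.

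By Lemma~\ref{local}(ii), $w$ is a product of at most twelve elements of order $3$ in $[[S]]_U$. Applying the claim once for each factor, starting from $Q=R'$, we get a unitary $y\in\Cs([[S]]')$ with $\|y\varphi_{R'}(g)y^*-\varphi_{wR'}(g)\|<\epsilon$ for $g\in F$. Take $v:=y^*h$.
\end{proof}

\begin{theorem}\label{main}
Let $T$ and $S$ be strongly orbit equivalent minimal homeomorphisms of the Cantor set. Then there is an isomorphism $\Cs([[T]])\to\Cs([[S]])$ which maps $\Cs([[T]]')$ onto $\Cs([[S]]')$.
\end{theorem}

\begin{proof}
We may assume that the conclusion of Lemma~\ref{exist} holds. Let $(F_n)$ be an increasing sequence of finite sets with union $[[T]]$. Let $(\mathcal N_n)$ be a decreasing basis of neighborhoods of $T$ such that $\mathcal N_n$ satisfies Proposition~\ref{unique} for $(F_n,2^{-n})$. Pick $R_n\in\mathcal N_n\cap S[[S]]'$. Since $R_n,R_{n+1}\in\mathcal N_n$, we can choose $v_n\in\mathcal U_S$ inductively so that
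\[
\|v_{n+1}\varphi_{R_{n+1}}(g)v_{n+1}^*-v_n\varphi_{R_n}(g)v_n^*\|<2^{-n}\qquad(g\in F_n).
\]
By Lemma~\ref{mult}, $\Phi(g):=\lim_nv_n\varphi_{R_n}(g)v_n^*$ is a unitary representation. It extends to a unital $*$-homomorphism $\Phi\colon\Cs([[T]])\to\Cs([[S]])$. As $\mathcal U_S$ is closed and normalizes $\Cs([[S]]')$, we have
\begin{equation}\label{respect}
\Phi(\Cs([[T]]'))\subset\Cs([[S]]')\quad\text{and}\quad\Phi(\mathcal U_T)\subset\mathcal U_S.
\end{equation}

Now exchange the roles of $T$ and $S$, writing $\psi_Q$ for the maps defined on $[[S]]$ in the same way as $\varphi_R$. We obtain $Q_l\in T[[T]]'$ converging to $S$, unitaries $v'_l\in\mathcal U_T$, and a $*$-homomorphism $\Psi\colon\Cs([[S]])\to\Cs([[T]])$ with $\Psi(h)=\lim_lv'_l\psi_{Q_l}(h)(v'_l)^*$. It satisfies the analogue of \eqref{respect}.

We claim that $\Psi\circ\Phi$ is a pointwise limit of automorphisms $\Ad(v)$ with $v\in\mathcal U_T$. Fix $n$ and put $\tilde R_l:=\psi_{Q_l}(R_n)$. By Lemma~\ref{mult}, applied to $S$, the following hold for large $l$.
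\begin{enumerate}
\item[(a)] $\tilde R_l\in\mathcal N_n$, because $\tilde R_l\to R_n$.
\item[(b)] $\tilde R_l\in Q_l[[T]]'=T[[T]]'$, because $R_n\in S[[S]]'$.
\item[(c)] $\psi_{Q_l}(\varphi_{R_n}(g))=\varphi_{\tilde R_l}(g)$ for $g\in F_n$. Indeed, $\varphi_{R_n}(g)$ agrees with $R_n^j$ on the set $\{n_g=j\}$, so the left side agrees there with $\psi_{Q_l}(R_n^j)=\tilde R_l^j$.
\end{enumerate}
Take such an $l$ for which also $\|\Psi(h)-v'_l\psi_{Q_l}(h)(v'_l)^*\|<2^{-n}$ for $h\in\varphi_{R_n}(F_n)$. By (a), (b) and Proposition~\ref{unique}, applied to $T,\tilde R_l\in T[[T]]'$, there is $y\in\mathcal U_T$ with $\|ygy^*-\varphi_{\tilde R_l}(g)\|<2^{-n}$ for $g\in F_n$. By (c), the unitary $v:=\Psi(v_n)v'_ly\in\mathcal U_T$ satisfies
\[
\|\Psi(\Phi(g))-vgv^*\|<4\cdot2^{-n}\qquad(g\in F_n).
\]
This proves the claim. By symmetry, $\Phi\circ\Psi$ is a pointwise limit of automorphisms $\Ad(v)$ with $v\in\mathcal U_S$.

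Elliott's approximate intertwining (\cite[Corollary 2.3.4]{Ro} and its proof) now gives unitaries $a_n$ and $a'_n$ such that $\Ad(a_n)\circ\Phi$ and $\Ad(a'_n)\circ\Psi$ converge pointwise to mutually inverse isomorphisms. In that argument, $a'_n$ is chosen so that $\Ad(a'_n\Psi(a_n))\circ\Psi\circ\Phi$ is close to the identity on a given finite set, and $a_{n+1}$ is then chosen symmetrically. By the claim and \eqref{respect}, we can take $a_n\in\mathcal U_S$ and $a_n'\in\mathcal U_T$ throughout. The two limits therefore map $\Cs([[T]]')$ and $\Cs([[S]]')$ into each other.
\end{proof}

\section{What the $\Cs$-algebra remembers}\label{rec}

We now turn to the converse, and then to the applications. In order to use Theorem~\ref{her}, we must recognize the ideal $J_T$ without reference to the group. The argument is a linear relative of the commutator arguments by which A.~Le~Boudec and N.~Matte~Bon (\cite{LBMB}) analyze subgroups of groups of homeomorphisms.

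\begin{proposition}\label{weak}
Every non-trivial unitary representation $\eta$ of $[[T]]'$ weakly contains the restriction of $\pi_T$ to $[[T]]'$. Consequently, $J_T$ is the largest closed ideal of $\Cs([[T]]')$ which is properly contained in $I_T$.
\end{proposition}

\begin{proof}
Put $G:=[[T]]'$ and $G_V:=G\cap[[T]]_V$. Call an element of $G$ \emph{$\delta$-small} if it has order $3$ and its support has measure less than $\delta$ for all $\mu\in M(T)$. If $V$ is non-empty and clopen, then $\inf_{\mu}\mu(V)>0$. Also, the simple group $G_V$ is generated by its $\delta$-small elements, for every $\delta>0$.

We will move supports as follows. Let $(A_i)$ and $(B_i)$ be two finite families of disjoint clopen sets with $\mu(A_i)<\mu(B_i)$ for all $i$ and $\mu$. Then some $g\in G$ maps each $A_i$ onto a proper subset of $B_i$. Indeed, define $g$ on each $A_i$ by (C2), extend it to $X$ by (C1), and correct it off $\bigcup_iA_i$ by Lemma~\ref{local}(i).

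Let $D$ be the set of $n\geq1$ such that, for every $\delta>0$, there are $\delta$-small elements $w_1,\dots,w_n$ with disjoint supports and $\prod_i(1-\eta(w_i))\neq0$. Since $\eta$ is non-trivial, $1\in D$.

Suppose first that $D$ contains every $n\geq1$. Let $F\subset G\setminus\{1\}$ be finite and non-empty. For each $g\in F$ pick a point moved by $g$, with these points in different $T$-orbits. Taking small neighborhoods, we find non-empty clopen sets $V_g$ such that the sets $V_g$ and $gV_g$, $g\in F$, are all disjoint. After moving supports, we get elements $w_g$ of order $3$, with support properly contained in $V_g$, such that $\prod_g(1-\eta(w_g))\neq0$.

The elements $w_g$ and $gw_gg^{-1}$ all commute. So the range of this product contains a unit vector $\xi$ with
\[
\eta(w_g)\xi=\lambda_g\xi,\qquad\eta(gw_gg^{-1})\xi=\lambda'_g\xi,\qquad\lambda_g\neq1,
\]
for all $g\in F$. By Lemma~\ref{local}(i), applied to the complement in $V_g$ of the support of $w_g$, there is $t_g\in G_{V_g}$ which conjugates $w_g$ to its inverse. Replacing $\xi$ by $\eta(t_g)\xi$ changes $\lambda_g$ to $\overline{\lambda_g}\neq\lambda_g$, and leaves the other eigenvalues unchanged. Thus we may assume that $\lambda_g\neq\lambda'_g$ for all $g\in F$.

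Now $\eta(g)\xi$ and $\xi$ are eigenvectors of $\eta(gw_gg^{-1})$ with different eigenvalues, so $\langle\eta(g)\xi,\xi\rangle=0$ for $g\in F$. Hence $\eta$ weakly contains the regular representation. As $G$ is amenable, $\eta$ weakly contains every representation.

Suppose instead that $n\in D$ and $n+1\notin D$, the latter being witnessed by $\delta>0$. Fix $x\in X$ and a clopen neighborhood $V\neq X$ of $x$. After moving supports, we find $\delta$-small elements $w_1,\dots,w_n\in G_V$ with disjoint supports and $\prod_i(1-\eta(w_i))\neq0$. In the range of this product, take a unit eigenvector $\xi_V$ of $\eta(w_1)$; its eigenvalue is not $1$. By the choice of $\delta$, every $\delta$-small element of $G_{X\setminus V}$ fixes $\xi_V$. Hence $G_{X\setminus V}$ fixes $\xi_V$.

Let $g\in G$. If $gx=x$, then $g\in G_{X\setminus V}$ for small $V$, and $\langle\eta(g)\xi_V,\xi_V\rangle=1$. If $gx\neq x$, then $gw_1g^{-1}\in G_{X\setminus V}$ for small $V$. In that case $\xi_V$ and $\eta(g)\xi_V$ are eigenvectors of $\eta(gw_1g^{-1})$ with different eigenvalues, and $\langle\eta(g)\xi_V,\xi_V\rangle=0$. Therefore $\eta$ weakly contains the permutation representation of $G$ on $\ell^2(Gx)$. Since $Gx$ is the $T$-orbit of $x$, this is the composition of $\pi_T$ with a representation of the simple $\Cs$-algebra $A_T$. So $\eta$ weakly contains $\pi_T|_G$.

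For the last assertion, let $J$ be a closed ideal properly contained in $I_T$. The representation of $G$ in $\Cs(G)/J$ is non-trivial, so $J\subset J_T$. Finally, $J_T\neq I_T$ because $H_T\neq0$.
\end{proof}

\begin{theorem}\label{converse}
If $\Cs([[T]]')\cong\Cs([[S]]')$, then there is an isomorphism of ordered groups $\theta\colon K^0(T)\to K^0(S)$ with $\theta[1_X]-[1_X]\in\Inf(S)$. Moreover, $T$ and $S$ are orbit equivalent, and $A_T$ is stably isomorphic to $A_S$.
\end{theorem}

\begin{proof}
The group $[[T]]'$ is perfect, so $I_T$ is the kernel of the only character of $\Cs([[T]]')$. Thus an isomorphism takes $I_T$ to $I_S$. By Proposition~\ref{weak}, it also takes $J_T$ to $J_S$, and so $H_T\cong H_S$. By Theorem~\ref{her}, these are full hereditary subalgebras of $A_T$ and $A_S$. Brown's theorem (\cite[Theorem 2.8]{Br}) gives the stable isomorphism, and we obtain an isomorphism of ordered groups
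\[
\theta\colon K_0(A_T)\cong K_0(H_T)\cong K_0(H_S)\cong K_0(A_S),
\]
where the outer maps are induced by the inclusions.

Let $a_n:=\frac1n\sum_{j<n}u^j\in A_T$. Then $1-a_n^*a_n$ is a positive contraction in $H_T$, and every tracial state of $A_T$ takes the value $1-1/n$ on it. So restriction to $H_T$ preserves the norm of bounded positive traces, and the same holds for $S$.

Let $\tau$ be a tracial state of $A_S$. Its restriction gives a tracial state of $H_S\cong H_T$. This extends to a bounded positive trace $\tau'$ on $A_T$, because $H_T$ is full and hereditary in the unital algebra $A_T$. By the previous paragraph, $\tau'$ is a state. Hence $\tau(\theta[1_X])=\tau'([1_X])=1$. As $\tau$ was arbitrary, $\theta[1_X]-[1_X]\in\Inf(S)$. Orbit equivalence now follows from Theorem~\ref{gps}.
\end{proof}

Together, Theorems~\ref{gps}, \ref{main} and~\ref{converse} give a classification.

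\begin{corollary}\label{class}
Let $T$ and $S$ be minimal homeomorphisms of the Cantor set, and assume that $\Inf(T)=0$. The following conditions are equivalent:
\begin{enumerate}
\item[(i)] $T$ and $S$ are strongly orbit equivalent;
\item[(ii)] $C(X)\rtimes_T\Z\cong C(X)\rtimes_S\Z$;
\item[(iii)] $\Cs([[T]]')\cong\Cs([[S]]')$.
\end{enumerate}
\end{corollary}

Sugisaki proved in \cite{Su} that the strong orbit equivalence class of any Cantor minimal system contains minimal subshifts of every finite positive entropy.

\begin{corollary}\label{many}
For every minimal homeomorphism $T$ of the Cantor set, there are continuum many pairwise non-isomorphic, finitely generated, simple and amenable groups $G$ with $\Cs(G)\cong\Cs([[T]]')$.
\end{corollary}

\begin{proof}
For $t>0$, let $S_t$ be a minimal subshift of entropy $t$ which is strongly orbit equivalent to $T$. Entropy is invariant under flip conjugacy. So, by (F4), the amenable groups $[[S_t]]'$ are simple, finitely generated and pairwise non-isomorphic. Apply Theorem~\ref{main}.
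\end{proof}

Here is an explicit pair of groups with the same $\Cs$-algebra.

\begin{example}\label{subst}
Let $S$ be the subshift of the substitution $0\mapsto0011$, $1\mapsto0101$. This substitution is primitive, proper and aperiodic, and all entries of its incidence matrix equal $2$. By \cite{DHS}, $K^0(S)\cong\Z[1/2]$, with the usual order and unit $1$. Hence $S$ is strongly orbit equivalent to the dyadic odometer $T$, and $\Cs([[S]]')\cong\Cs([[T]]')$.

The group $[[S]]'$ is infinite, simple and finitely generated, so it is not elementary amenable (\cite{Ch}). In contrast, $[[T]]$ is an increasing union of the groups $\Z^{2^n}\rtimes\Sym(2^n)$ (\cite[Proposition 2.1]{Ma13}), so $[[T]]'$ is locally virtually abelian.
\end{example}

\begin{remark}\label{gap}
Theorem~\ref{main} requires an order isomorphism $K^0(T)\to K^0(S)$ which preserves the unit, while Theorem~\ref{converse} provides one which preserves it up to an infinitesimal. We do not know whether either condition characterizes the isomorphism of $\Cs([[T]]')$ and $\Cs([[S]]')$ when $\Inf(T)\neq0$. A test case is the group $\Z[1/2]\oplus\Z$, with the strict order from the first coordinate and the two units $(1,0)$ and $(1,1)$.
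\end{remark}

\end{document}
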